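\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\pa}{\partial}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\up}[1]{\lceil #1\rceil}

\newtheorem{defi}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Boltzmann equation with general potentials]
{Boltzmann equation with general intermolecular potentials near Maxwellian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theory of the Boltzmann equation near equilibrium covers hard spheres, inverse power laws and kernels modelled on them. It does not cover the Lennard-Jones, Morse and Debye--Yukawa potentials, or smooth potentials of finite range. We treat all of these with their exact cross sections. For every nonzero radial potential whose force is $O(\rho^{-1-p})$ at infinity for some $p>1$, we prove (i) local well-posedness for large smooth data, and (ii) global well-posedness near Maxwellian on the torus, with convergence at the rate $e^{-ct^{2/3}}$. The convergence is exponential for the Lennard-Jones potential. The proof uses only two bounds on an angular moment of the kernel, which may be a measure. It develops the linear-quasilinear method of He and Zhou: collisions are split according to their size, at a threshold that tends to zero in time.
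\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper concerns the Cauchy problem for the Boltzmann equation when the molecules interact through a potential without scaling symmetry. We start with the collision kernels that such potentials produce.

\subsection{The collision kernel of a pair potential}
\subsubsection{Boltzmann equation} On the torus $\TT^3=[-\pi,\pi]^3$ we consider
\begin{equation}\label{BE}
\pa_tF+v\cdot\nabla_xF=Q(F,F),\qquad F|_{t=0}=F_0,
\end{equation}
where
\[
Q(G,F)(v)=\int_{\R^3}\int_{(0,\pi/2]}\int_0^{2\pi}(G'_*F'-G_*F)\,\frac{d\varphi}{2\pi}\,B(|v-v_*|,d\theta)\,dv_* .
\]
Here $F'=F(v')$, $G_*=G(v_*)$ and $G'_*=G(v'_*)$, with
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma,
\]
and $(\theta,\varphi)$ are the spherical coordinates of $\sigma$ around $v-v_*$. The kernel $B(r,\cdot)$ is a nonnegative measure that depends measurably on the relative speed $r$. The product $F'_*F'$ is even in $\sigma$, so a deviation angle $\theta>\pi/2$ is counted as $\pi-\theta$.

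\subsubsection{Admissible potentials}
\begin{defi}\label{adm}
A potential $\phi$ is admissible if there are $\rho_0\ge0$ and $p>1$ such that $\phi$ is $C^2$ and not identically zero on $(\rho_0,\infty)$, and
\[
\phi(\rho)\to0,\qquad \phi'(\rho)=O(\rho^{-1-p})\qquad\text{as }\rho\to\infty .
\]
\end{defi}
The relative position of two molecules obeys $\ddot y=-2\nabla\phi(|y|)$. Let $\theta(\zeta,r)$ be the deviation angle of the orbit with incoming speed $r$ and impact parameter $\zeta$. If the orbit reaches the core $|y|\le\rho_0$ or never escapes, $\theta(\zeta,r)$ may be prescribed by any measurable rule. The kernel of $\phi$ is
\begin{equation}\label{kernel}
B(r,E)=2\pi r\int_0^\infty \mathrm 1_E(\theta(\zeta,r))\,\zeta\,d\zeta,\qquad E\subset(0,\pi/2].
\end{equation}

\subsubsection{Examples} For $\phi=\rho^{-p}$, scaling gives $B=r^{1-4/p}\,b(\theta)\,d\theta$. The following admissible potentials have no such product structure.
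\begin{itemize}
\item For the Lennard-Jones potential $\rho^{-12}-\rho^{-6}$ and the Morse potential $e^{-2(\rho-1)}-2e^{-(\rho-1)}$, the deviation is not monotone in $\zeta$. The cross section blows up at rainbow angles that move with $r$, and slow molecules can orbit each other.
\item For the Debye--Yukawa potential $\rho^{-1}e^{-\rho}$, the angle at which screening sets in depends on $r$.
\item For a potential with finite range and bounded force, the mass of $B(r,\cdot)$ is of order $r$, as for hard spheres. All of it, however, sits on angles $\theta=O(r^{-2})$.
\end{itemize}

\subsection{Mathematical problem}
\subsubsection{Earlier work}
Under Grad's angular cutoff \cite{Grad}, global solutions near Maxwellian were constructed by Ukai \cite{Ukai74} for hard potentials, and by Caflisch \cite{Caf} and Guo \cite{Guo} for soft potentials. Strain and Guo \cite{SG} obtained stretched exponential rates in the soft range. Inverse power laws without cutoff were treated by Gressman and Strain \cite{GS} and by Alexandre, Morimoto, Ukai, Xu and Yang \cite{AMUXY12}. He and Zhou \cite{HZ} reached the Rutherford cross section with cutoff. Other work has enlarged the class of data; see for instance \cite{DLSS,SS,CSZ}. These results assume that the kernel is controlled by a product $\Phi(r)b(\theta)$.

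Much less is known for other potentials. Alexandre and Villani \cite{AV} constructed renormalized solutions with defect measure for a wide class of kernels, without uniqueness. Drange \cite{Dr} studied the linearized operator for radially truncated power laws. The Debye--Yukawa interaction has been studied through model kernels of product form \cite{MUXY,TW}.

On the other hand, potentials of finite range are the ones for which \eqref{BE} has been derived from Newton's laws. This was done for short times in \cite{GST,PSS}. Following the hard-sphere theorem \cite{DHM}, it was recently done for long times in \cite{DJW,OAI}. In this long-time theory the existence of a regular solution of \eqref{BE} is a hypothesis.

\subsubsection{The problem}
Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $F=\mu+G$. Mass, momentum and energy are conserved, and we normalize them by
\begin{equation}\label{moments}
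\int_{\TT^3\times\R^3}G_0\,(1,v,|v|^2)\,dx\,dv=0 .
\end{equation}
We ask whether, for the kernel \eqref{kernel} of a general potential, every small smooth $G_0$ gives a unique global solution that converges to $\mu$. To our knowledge this was open for each of the examples above.

\subsubsection{Assumptions on the kernel}
For $0<s\le1$ put
\[
\omega_s(r)=\int\min\{1,\jp r\sin\theta\}^{2s}B(r,d\theta),\qquad \jp r=(1+r^2)^{1/2}.
\]
The function $\omega_1$ plays the role that $r^{-3}W^\epsilon(r)^2$ plays in \cite{HZ}, where $W^\epsilon$ is the characteristic function of that paper. We use two assumptions.
\begin{itemize}
\item[\bf(A1)] For some $s\in(0,1)$, \ $\sup_{R\ge1}R^{-4}\int_0^R\omega_s(r)\,r^2dr<\infty$.
\item[\bf(A2)] For some $\kappa\ge0$, \ $\liminf_{r\to\infty}r^\kappa\omega_1(r)>0$.
\end{itemize}

\subsection{Main results}
The norm of $X^N_\beta$ is $\big(\sum_{|\alpha|\le N}\|e^{\beta|v|^2}\pa^\alpha_{x,v}G\|_{L^2}^2\big)^{1/2}$. The value $\beta=1/4$ corresponds to the usual weight $\mu^{-1/2}$.

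\begin{thm}\label{main}
Suppose that $B$ satisfies {\bf(A1)}, and let $N\ge23$.
\begin{enumerate}
\item {\bf(Local well-posedness)} Let $\beta_0>0$ and $0\le F_0\in X^N_{\beta_0}$. For some $T>0$, \eqref{BE} has a nonnegative classical solution in $L^\infty([0,T];X^N_{\beta_0/2})$. For any $T,\beta>0$ there is at most one nonnegative classical solution in $L^\infty([0,T];X^N_\beta)$.
\item {\bf(Global well-posedness and decay)} Suppose also {\bf(A2)}, and let $\beta_0>1/4$. There are $\beta_1>1/4$ and $\delta_0,c,C>0$ with the following property. If $F_0=\mu+G_0\ge0$ satisfies \eqref{moments} and $\|G_0\|_{X^N_{\beta_0}}\le\delta_0$, then the solution $F=\mu+G\ge0$ is global, and for all $t\ge0$
\begin{align}
\|G(t)\|_{X^{N-1}_{1/4}}&\le C\exp\big(-c\,t^{\frac2{2+\kappa}}\big)\|G_0\|_{X^N_{\beta_0}},\label{maindecay}\\
\|G(t)\|_{X^N_{\beta_1}}&\le C(1+t)^C\|G_0\|_{X^N_{\beta_0}}.\label{maingrowth}
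\end{align}
\end{enumerate}
\end{thm}

\begin{thm}\label{pot}
The kernel of every admissible potential satisfies {\bf(A1)}, and {\bf(A2)} with $\kappa=1$. Thus Theorem \ref{main} applies, with the rate $e^{-ct^{2/3}}$.

Suppose in addition that $\rho_0=0$ and that, for some $p_0\ge2$, $\rho^{p_0+1}\phi'(\rho)$ has a finite nonzero limit as $\rho\to0$. Then {\bf(A2)} holds with $\kappa=0$ and the rate is $e^{-ct}$. This includes the Lennard-Jones potential.
\end{thm}

\begin{rmk}
No sign or monotonicity of $\phi$ is required. The condition $p>1$ cannot be replaced by $p\ge1$, because the momentum transfer of the Coulomb potential is infinite and $Q$ is then undefined. The exponent $2/3$ is the one known for the Landau equation with Coulomb interaction \cite{SG}.
\end{rmk}

\begin{rmk}
The index $23$ is not optimized, and for hard spheres and inverse powers the cited results need far less regularity. The constants in part (2) rest on a compactness argument. The proof needs fast time decay, so it does not cover $x\in\R^3$. The kernel of \cite{HZ} misses {\bf(A1)} by a logarithm at $r=0$, so the theorem of that paper is not contained in ours.
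\end{rmk}

\subsection{Main difficulties}
The usual energy method identifies the norm dissipated by the linearized operator and bounds the nonlinear term in that norm. Three things prevent this here.
\begin{itemize}
\item[\bf(D1)] The dissipated norm is not known. The assumptions allow $Q(F,\cdot)$ to cost $2s$ derivatives, but they guarantee no gain of regularity.
\item[\bf(D2)] The weights do not match. For a general potential we know only that $r^{-1}\lesssim\omega_1(r)\lesssim r$ for large $r$.
\item[\bf(D3)] The cancellation lemma of \cite{ADVW,AV} needs regularity of $B$ in $r$, and we have none.
\end{itemize}

\subsection{Ideas and strategies}
\subsubsection{The linear-quasilinear method with a moving threshold}
He and Zhou \cite{HZ} met a form of {\bf(D1)} at small relative speeds. They treated the region $r\ge\eta$ by the linear method. In the region $r<\eta$ they kept the full solution $F\ge0$ as a coefficient, so that the dangerous term has a sign and the remainder is small with $\eta$. This idea is the basis of our proof. We modify it in three ways.
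\begin{itemize}
\item We split according to the size $\ell\sim\min\{1,\jp r\sin\theta\}$ of a collision. The singular region $\ell<\eta$ then carries the whole loss of derivatives.
\item We use positivity a second time, for the term in which one derivative falls on the coefficient. The tool is Glaeser's inequality \cite{Gl}, used as in the theory of degenerate elliptic equations \cite{OR}. The singular region then costs $\eta^{2-2s}\jp v^2$ and no derivative.
\item We let $\eta$ tend to zero as a power of time. The remaining loss is absorbed by a slowly decreasing Gaussian weight, a device taken from the local theory \cite{Ukai84,AMUXY10}.
\end{itemize}
The result is a polynomial bound on the $X^N$ norm that uses no lower bound on $B$. This removes {\bf(D1)} and {\bf(D2)}. The $L^2$ norm decays faster than any power, and interpolation closes the argument. Slow growth is played against fast decay in a similar way in \cite{TV}; see also \cite{SS}.

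\subsubsection{Estimates on a single orbit}
We prove the operator bounds for each fixed $(r,\theta)$, averaging only over rotations. The cancellation lemma then becomes a statement about two spherical means with close radii, which removes {\bf(D3)}. The gain of weight, familiar for product kernels from \cite{MS,HZ}, comes from an exact formula.

\subsection{Notations, function spaces and organization of the paper}
Let $w_\beta=e^{\beta|v|^2}$. For functions of $v$ we set
\[
\jp{F,H}_\beta=\int_{\R^3}w_\beta^2FH\,dv,\qquad |F|_\beta=\jp{F,F}_\beta^{1/2},\qquad |F|_{\beta,+}=|\jp vF|_\beta,
\]
\[
\up F_\beta=\sum_{j=0}^2\big|\jp v^5w_\beta\nabla_v^jF\big|_{L^\infty}.
\]
Integration in $x$ as well gives $(\cdot,\cdot)_\beta$, $\|\cdot\|_\beta$ and $\|\cdot\|_{\beta,+}$. Multi-indices $\alpha=(\alpha_x,\alpha_v)$ belong to $\mathbb N^6$. We put $\beta_\pm=\frac14\pm10^{-3}$. The constants in $\lesssim$ and $\sim$, and the constants $c$ and $C$, may depend on $N$ and $B$. They are uniform for $\beta$ in compact subsets of $(0,\infty)$.

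Sections \ref{s2} and \ref{s3} deal with the linearized operator. Section \ref{s4} bounds the collision operator, and Section \ref{s5} carries out the linear-quasilinear splitting. Theorem \ref{main} is proved in Section \ref{s6}. The Appendix contains the macroscopic estimate and the proof of Theorem \ref{pot}.

\section{Coercivity estimate}\label{s2}
\subsection{Elementary results}
As in Carleman's representation \cite{Car}, we regard a collision as a rectangle:
\[
v'=v+a,\quad v'_*=v+b,\quad v_*=v+a+b,\qquad a\perp b,\quad |a|=r\sin\tfrac\theta2\le|b|=r\cos\tfrac\theta2 .
\]
A \emph{collision measure} is an $O(3)$-invariant $\sigma$-finite measure $\nn$ on the set $\{a\perp b,\ 0<|a|\le|b|\}$. Let $\EE$ be the mean over the $O(3)$-orbit of $(a,b)$, and put
\[
Q_\nn(G,F)=\int\EE\,(G'_*F'-G_*F)\,d\nn,\qquad \mathcal L_\nn H=-Q_\nn(\mu,H)-Q_\nn(H,\mu).
\]
The image $\mm$ of $\frac{d\varphi}{2\pi}B(r,d\theta)\,dv_*$ is a collision measure independent of $v$, and $Q=Q_\mm$. We write $\mathcal L=\mathcal L_\mm$. Every $Q_\nn$ obeys the Leibniz rule in $x$ and $v$, and $Q_\nn(\mu,\mu)=0$. The measure $dv\,d\nn$ is preserved by each of the maps
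\begin{equation}\label{sym}
(v,a,b)\mapsto(v,-a,b),\qquad(v+a,-a,b),\qquad(v+a+b,-a,-b).
\end{equation}
The second exchanges primed and unprimed velocities. The third exchanges starred and unstarred ones.

Define
\[
\ell=\min\Big\{1,\frac{|a|\jp b}{|b|}\Big\},\qquad [\nn]_q=\sup_{R\ge1}R^{-4}\int_{|b|\le R}\ell^q\,d\nn .
\]
Then $\ell\ge\min\{1,|a|\}$, $\ell\ge|a|/|b|$ and $\ell\sim\min\{1,\jp r\sin\theta\}$. Assumption {\bf(A1)} says that $[\mm]_{2s}<\infty$, and it implies $[\mm]_2<\infty$. The restriction $\mm_n$ of $\mm$ to $\{|a|\ge1/n,\ |b|\le n\}$ is a finite measure.

\begin{lem}\label{weights}
For $j\ge0$ and $0\le k\le N$,
\begin{gather}
|\jp v^{j+1}F|_\beta\lesssim|\jp v^j\nabla_vF|_\beta,\label{hardy}\\
\sup_x\up F_\beta\lesssim\|F\|_{X^{11}_\beta},\qquad
\|F\|_{X^k_\beta}\lesssim\|F\|_\beta^{1-k/N}\|F\|_{X^N_\beta}^{k/N}.\label{interp}
\end{gather}
The embedding $X^N_\beta\subset X^{N-1}_\beta$ is compact.
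\end{lem}
\begin{proof}
We have $\operatorname{div}(v\jp v^{2j}w_\beta^2)\ge(3+4\beta|v|^2)\jp v^{2j}w_\beta^2$. Multiplying by $F^2$ and integrating by parts gives \eqref{hardy}, first for compactly supported $F$ and then by truncation. Thus a factor $\jp v$ costs at most one derivative. The first bound in \eqref{interp} follows from $H^4(\TT^3\times\R^3)\subset L^\infty$, since $2+5+4=11$. One integration by parts and \eqref{hardy} give $\|F\|_{X^k_\beta}^2\lesssim\|F\|_{X^{k-1}_\beta}\|F\|_{X^{k+1}_\beta}$, which implies the second bound. Compactness follows from \eqref{hardy} and Rellich's theorem.
\end{proof}

Let $\mathcal S_\varrho F(v)$ be the mean of $F$ over the sphere with center $v$ and radius $\varrho$. With $\Sigma(y)=y^{-1}\sinh y$, for $c>0$ we have
\begin{equation}\label{gauss}
\mathcal S_\varrho(e^{-c|\cdot|^2})(v)=e^{-c(|v|^2+\varrho^2)}\,\Sigma(2c|v|\varrho)\sim\frac{e^{-c(|v|-\varrho)^2}}{1+|v|\varrho}.
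\end{equation}

\begin{lem}\label{avg}
Let $\mathcal G_c=e^{-c|v_*|^2}+e^{-c|v'_*|^2}$ and $q\ge0$. Then $\int\ell^q\mathcal G_c\,d\nn\lesssim[\nn]_q\jp v^2$. Moreover,
\[
\iint\ell^q\mathcal G_c\,|f(v+ta)|^2\,dv\,d\nn\lesssim[\nn]_q\,|\jp vf|_{L^2}^2
\]
for $t\in\{0,1\}$. The same holds for all $|t|\le1$ if the integral is restricted to $|a|\le1$.
\end{lem}
\begin{proof}
The last expression in \eqref{gauss} is $\lesssim\jp v^{-2}\min\{1,\jp v/\varrho\}^5$. Indeed, its denominator is $\gtrsim\jp v^2$ when $|v|/2\le\varrho\le2\jp v$, and otherwise its numerator has Gaussian decay in $\max\{|v|,\varrho\}$. We use this with $\varrho=|b|$ and $\varrho=r$ and sum over dyadic ranges of $|b|$. This gives the first claim and the case $t=0$. The case $t=1$ follows from the second map in \eqref{sym}. If $|a|\le1$, translating $v$ by $ta$ changes $\mathcal G_c$ into a function $\lesssim\mathcal G_{c/2}$.
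\end{proof}

The next lemma replaces the cancellation lemma.

\begin{lem}\label{cancel}
For $0\le\epsilon\le\beta/10$,
\[
|Q_\nn(G,F)|_{\beta+\epsilon}\lesssim\Big(\int\ell^2\jp b^{-5}d\nn\Big)|G|_\beta\up F_{\beta+5\epsilon}\lesssim[\nn]_2\,|G|_\beta\up F_{\beta+5\epsilon}.
\]
\end{lem}
\begin{proof}
The second inequality is a dyadic summation. For the first, fix an orbit and write
\[
\EE(G'_*F'-G_*F)=\EE\big[G(v+b)\big(F(v+a)-F(v)\big)\big]+F\,(\mathcal S_{|b|}-\mathcal S_r)G=:I_1+I_2 .
\]

\underline{Estimate of $I_1$.} For $|t|\le1$ put $y=v+ta$ and $z=y+b$. Since $a\perp b$, we have $|v|^2+|z|^2=|y|^2+|v+b|^2$. Also $|v|\le|y|+|b|\le2|y|+|z|$, so $|v|^2\le5(|y|^2+|z|^2)$. Hence
\[
\frac{w_{\beta+\epsilon}(v)}{w_\beta(v+b)\,\jp y^5w_{\beta+5\epsilon}(y)}\le e^{-\beta|z|^2/2}\jp y^{-5}\lesssim\jp b^{-5}.
\]
If $|a|>1$ we use this with $t=0,1$. If $|a|\le1$ we first symmetrize in $a\mapsto-a$ and apply Taylor's formula to second order. In both cases
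\[
w_{\beta+\epsilon}|I_1|\lesssim\ell^2\jp b^{-5}\up F_{\beta+5\epsilon}\,\mathcal S_{|b|}|w_\beta G|,
\]
and $\mathcal S_{|b|}$ is a contraction on $L^2$.

\underline{Estimate of $I_2$.} The Fourier multiplier of $\mathcal S_\varrho$ is $\sin(\varrho|\xi|)/(\varrho|\xi|)$. Its derivative in $\varrho$ is at most $2/\varrho$ in modulus. Therefore
\[
\|\mathcal S_{|b|}-\mathcal S_r\|_{L^2\to L^2}\le2\log(r/|b|)\le|a|^2/|b|^2\le\ell^2 .
\]
Split $G$ at $|v|=|b|/2$. The outer part has $L^2$ norm $\lesssim\jp b^{-5}|G|_\beta$. The two spherical means of the inner part are supported in $|v|\ge|b|/2$, where $w_{\beta+\epsilon}|F|\lesssim\jp b^{-5}\up F_{\beta+5\epsilon}$. Thus $|I_2|_{\beta+\epsilon}\lesssim\ell^2\jp b^{-5}|G|_\beta\up F_{\beta+5\epsilon}$.
\end{proof}

From now on $\nn$ is a \emph{finite} collision measure, and constants do not depend on it. When the functions have finite $\up\cdot_\beta$ norms, Lemma \ref{cancel} allows us to pass from $\mm_n$ to $\mm$.

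Fix $\beta$ and put $M=w_\beta^{-1}$, $g=w_\beta G$, $f=w_\beta F$ and $h=w_\beta H$. Conservation of energy gives
\begin{equation}\label{conj}
w_\beta Q_\nn(G,F)=\int M_*(g'_*f'-g_*f)\,d\nn .
\end{equation}
Let $J_G^\pm=\frac12(M_*g'_*\pm M'_*g_*)$. Under the second map in \eqref{sym}, $J_G^+$ is even and $J_G^-$ is odd. It follows that
\begin{equation}\label{decomp}
\jp{Q_\nn(G,F),H}_\beta=-\mathcal N_G(F,H)+\mathcal A_G(F,H)+\jp{V_GF,H}_\beta,
\end{equation}
where
\begin{gather*}
\mathcal N_G(F,H)=\frac12\iint J_G^+(f'-f)(h'-h)\,dv\,d\nn,\\
\mathcal A_G(F,H)=\iint J_G^-f'h\,dv\,d\nn,\qquad V_G=\int(J_G^+-G_*)\,d\nn .
\end{gather*}
Note that $\mathcal A_G(H,H)=0$, and that $\mathcal N_G(H,H)\ge0$ when $G\ge0$.

\subsection{Gain of weight from $V_\mu$}
\begin{lem}\label{gain}
For $\frac14\le\beta\le\beta_+$,
\[
V_\mu(v)\le C[\nn]_2\,e^{-|v|^2/250}-c\,\mathrm 1_{|v|\ge4}\int_{r\le5|v|/4}\min\{1,|a|^2\}\,\mathcal S_r\mu(v)\,d\nn .
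\]
\end{lem}
\begin{proof}
The function $J_\mu^+$ is the mean of $\mu_*^{1-\lambda}(\mu'_*)^\lambda$ over $\lambda=2\beta$ and $\lambda=1-2\beta$. Both values lie in $[0.498,0.502]$. We have
\[
\mu_*^{1-\lambda}(\mu'_*)^\lambda=e^{-\lambda(1-\lambda)|a|^2/2}\,\mu\big(v+b+(1-\lambda)a\big),
\]
and $\varrho:=|b+(1-\lambda)a|$ satisfies $r^2-\varrho^2=\lambda(2-\lambda)|a|^2$. By \eqref{gauss},
\[
\mathcal R:=\frac{\EE\,\mu_*^{1-\lambda}(\mu'_*)^\lambda}{\EE\,\mu_*}=e^{\lambda|a|^2/2}\,\frac{\Sigma(|v|\varrho)}{\Sigma(|v|r)} .
\]
We must bound $(\mathcal R-1)\mathcal S_r\mu$ from above.

\underline{\it Case 1: $|v|\ge4$ and $r\le5|v|/4$.} The function
\[
y^{-1}(\log\Sigma)'(y)=y^{-1}(\coth y-y^{-1})=\sum_{k\ge1}\frac2{y^2+\pi^2k^2}
\]
is decreasing. At $y=5|v|^2/4\ge20$ it is at least $0.76\,|v|^{-2}$. Integrating over $|v|\varrho\le y\le|v|r$, we get
\[
\log\mathcal R\le\lambda|a|^2\big(0.5-0.38(2-\lambda)\big)\le-|a|^2/50 .
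\]
So $\mathcal R-1\le-c\min\{1,|a|^2\}$.

\underline{\it Case 2: $|v|<4$ or $r>5|v|/4$.} Since $\Sigma$ is increasing, $\mathcal R\le e^{|a|^2}$. Since $|v_*|\ge|r-|v||$, we obtain
\[
(\mathcal R-1)\mathcal S_r\mu=(1-\mathcal R^{-1})\,\EE\,\mu_*^{1-\lambda}(\mu'_*)^\lambda\le\ell^2e^{-0.24(r-|v|)^2}\lesssim\ell^2e^{-(|v|^2+r^2)/250}.
\]
Integration against $\nn$ finishes the proof.
\end{proof}

\subsection{Lower bound of $\jp{\mathcal LH,H}_\beta$}
\begin{thm}\label{coer}
Let $\frac14\le\beta\le\beta_+$. Then
\begin{equation}\label{coer1}
\jp{\mathcal L_\nn H,H}_\beta\ge-C[\nn]_2|H|_{\beta_-}^2 .
\end{equation}
Under {\bf(A1)} and {\bf(A2)}, if $\up H_\beta<\infty$, then
\begin{equation}\label{coer2}
\jp{\mathcal LH,H}_\beta\ge c\,|\jp v^{-\kappa/2}H|_\beta^2-C|H|_{\beta_-}^2 .
\end{equation}
\end{thm}
\begin{proof}
Lemma \ref{cancel}, with the parameters $0.24$ and $\epsilon=0.024$, gives
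\[
|\jp{Q_\nn(H,\mu),H}_\beta|\le|Q_\nn(H,\mu)|_{0.264}\,|H|_{2\beta-0.264}\lesssim[\nn]_2|H|_{\beta_-}^2 .
\]
By \eqref{decomp}, $\jp{Q_\nn(\mu,H),H}_\beta\le\jp{V_\mu H,H}_\beta$. Since $e^{-|v|^2/250}w_\beta^2\le w_{\beta_-}^2$, Lemma \ref{gain} proves \eqref{coer1}.

For \eqref{coer2} we take $\nn=\mm_n$, keep the negative term of Lemma \ref{gain}, and let $n\to\infty$. For $4\le|v|\le r\le|v|+1$, \eqref{gauss} gives $\mathcal S_r\mu(v)\gtrsim|v|^{-2}$. For large $|v|$ the negative term therefore has modulus
\[
\gtrsim|v|^{-2}\int_{|v|}^{|v|+1}\omega_1(r)\,r^2dr\gtrsim|v|^{-\kappa}.
\]
Bounded values of $v$ are covered by the term $C|H|^2_{\beta_-}$.
\end{proof}

\section{Spectral gap estimate}\label{s3}
Let $\PP$ be the orthogonal projection, for $\jp{\cdot,\cdot}_{1/4}$, onto the span of $\mu$, $v_j\mu$ and $|v|^2\mu$. By \eqref{sym}, $\PP Q_\nn(F,F)=0$ and $\mathcal L_\nn$ is symmetric. With $u=H/\mu$,
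\begin{equation}\label{dirichlet}
\mathcal D_\nn(H):=\jp{\mathcal L_\nn H,H}_{1/4}=\tfrac14(2\pi)^{-3/2}\iint\mu\mu_*(u'+u'_*-u-u_*)^2\,dv\,d\nn\ge0 .
\end{equation}
The same holds for $\mm$, and we write $\mathcal D=\mathcal D_\mm$. We remove the last term of \eqref{coer2} by a compactness argument of the classical type \cite{Grad,Guo}.

\begin{thm}\label{gap}
Under {\bf(A1)} and {\bf(A2)}, if $\up H_{1/4}<\infty$, then
\[
\mathcal D(H)\ge c\,|\jp v^{-\kappa/2}(H-\PP H)|_{1/4}^2 .
\]
\end{thm}
\begin{proof}
Fix $n$ such that $\nn=\mm_n\ne0$.

{\it Step 1: The null space of $\mathcal D_\nn$.} Let $\Delta_au=u(\cdot+a)-u$. Suppose that $u\in L^2_{loc}$ and that the integral in \eqref{dirichlet} vanishes. Then any mollification $\tilde u$ of $u$ satisfies $\Delta_a\Delta_b\tilde u=0$ for all $(a,b)$ in some orbit. For fixed $a$, these vectors $b$ form a circle that generates the plane $a^\perp$ as a group. So the identity holds for all $b\perp a$. Repeating the argument with the roles of $a$ and $b$ exchanged, we find that it holds for all orthogonal pairs.

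Thus $\nabla^2\tilde u$ is a multiple of the identity matrix. The multiple is constant, because $\pa_i\pa_j^2\tilde u=\pa_j(\pa_i\pa_j\tilde u)=0$ for $i\ne j$. Hence $\tilde u$, and then $u$, lies in the span of $1$, $v_j$ and $|v|^2$.

{\it Step 2: Compactness.} With $h=w_{1/4}H$ we have $\mathcal D_\nn(H)=\int(\nu h-Kh)h\,dv$. Here $\nu=\int\mu_*d\nn$ is continuous and positive, and
\[
Kh=\int\big(\sqrt{\mu_*\mu'_*}\,h'+\sqrt{\mu_*\mu'}\,h'_*-\sqrt{\mu\mu_*}\,h_*\big)\,d\nn .
\]
We claim that $\jp v^{\kappa/2}K\jp v^{\kappa/2}$ is compact on $L^2$. It is a sum of operators $h\mapsto\int k(v,a,b)h(v+z)\,d\nn$ with $z\in\{a,b,a+b\}$. Each $k$ is continuous and tends to $0$ as $|v|\to\infty$, uniformly on the compact support of $\nn$. By uniform approximation we may assume that $k=k_1(v)k_2(a,b)$, with $k_1,k_2$ continuous and $k_1$ compactly supported.

The operator is then $k_1(v)m(D)$, where $m(\xi)=\int\EE(k_2e^{iz\cdot\xi})\,d\nn$. On each orbit, $\EE(k_2e^{iz\cdot\xi})$ is the Fourier transform of a bounded density on a sphere, so it tends to $0$ as $|\xi|\to\infty$. By dominated convergence $m(\xi)\to0$. Hence $k_1(v)m(D)$ is compact.

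{\it Step 3: Conclusion.} If the theorem fails, there are $H_j$ with $\PP H_j=0$, $|\jp v^{-\kappa/2}H_j|_{1/4}=1$ and $\mathcal D(H_j)\to0$. A subsequence converges weakly in this weighted space. The form $\mathcal D_\nn\le\mathcal D$ is bounded and nonnegative there, so it vanishes on the limit. The limit also has zero mass, momentum and energy. By Step 1 it is $0$. Step 2 now gives $\int\nu h_j^2\,dv\to0$. Hence $H_j\to0$ in $L^2_{loc}$, and so $|H_j|_{\beta_-}\to0$. This contradicts \eqref{coer2} with $\beta=1/4$.
\end{proof}

\section{Upper bound estimate}\label{s4}
In this section $\beta>0$ is fixed and is dropped from the notation.

\subsection{Upper bounds of $Q_\nn$ and its three parts}
\begin{prop}\label{upper}
The following bounds hold:
\begin{align}
|\jp{Q_\nn(G,F),H}|&\lesssim[\nn]_0\up G\,|F|_+|H|_+,\label{u1}\\
|\jp{Q_\nn(G,F),H}|&\lesssim[\nn]_2\up G\,|\nabla_v^2F|_+|H|_+,\label{u2}\\
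|V_G(v)|&\lesssim[\nn]_2\up G\jp v^2,\label{u3}\\
|\mathcal A_G(F,H)|&\lesssim[\nn]_2\up G\,|\nabla_vF|_+|H|_+,\label{u4}\\
\mathcal N_M(F,F)&\lesssim[\nn]_2\,|\nabla_vF|_+^2 .\label{u5}
\end{align}
\end{prop}
\begin{proof}
We have $|g|_{W^{2,\infty}}\lesssim\up G$, and \eqref{hardy} gives $\sum_{i\le j}|\jp v\nabla^if|_{L^2}\lesssim|\nabla_v^jF|_+$. Put $\mathcal G=\mathcal G_{\beta/2}$. The integrand in \eqref{conj} is bounded by $\up G\mathcal G(|f|+|f'|)$. Thus \eqref{u1} follows from the Cauchy--Schwarz inequality and Lemma \ref{avg}. Taking absolute values in the same way handles the region $\ell=1$ in the other four bounds.

In the region $\ell<1$ we have $|a|\le\ell<1$. For fixed $v$ and $b$, regard
\[
\Phi_1=M_*(g'_*f'-g_*f),\qquad \Phi_2=J_G^+-G_*,\qquad \Phi_3=J_G^-
\]
as functions of $a$. They vanish at $a=0$, so
\[
|\Phi_i(a)+\Phi_i(-a)|\le\int_{-1}^1|\pa_t^2\Phi_i(ta)|\,dt .
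\]
Within distance $1$ of $v+b$, the derivatives of $M$ of order at most two are $\lesssim\mathcal G$. Hence
\begin{gather*}
|\Phi_1(a)+\Phi_1(-a)|\lesssim\ell^2\mathcal G\up G\Big(|f(v)|+\sum_{j\le2}\int_{-1}^1|\nabla^jf(v+ta)|\,dt\Big),\\
|\Phi_i(a)+\Phi_i(-a)|\lesssim\ell^2\mathcal G\up G\quad(i=2,3),\qquad |\Phi_3(a)|\lesssim\ell\,\mathcal G\up G .
\end{gather*}
With the first map in \eqref{sym} and Lemma \ref{avg}, this gives \eqref{u2} and \eqref{u3}. The bound $|f'-f|\le\ell\int_0^1|\nabla f(v+ta)|\,dt$ gives \eqref{u5}. For \eqref{u4}, write $J_G^-f'h=\Phi_3(f'-f)h+\Phi_3fh$ and symmetrize the last term in $a$.
\end{proof}

\subsection{Quasilinear estimate}
\begin{prop}\label{quasi}
Let $F\ge0$. Then $\mathcal N_F(H,H)\ge0$ and
\begin{equation}\label{q1}
\jp{Q_\nn(F,H),H}\le-\mathcal N_F(H,H)+C[\nn]_2\up F\,|H|_+^2 .
\end{equation}
If moreover $|w\tilde F|^2\le A\,wF$ for a constant $A$, then for every $\delta>0$
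\begin{equation}\label{q2}
|\jp{Q_\nn(\tilde F,G),H}|\le\delta\,\mathcal N_F(H,H)+C[\nn]_2\Big(\frac A\delta|\nabla_vG|_+^2+\up{\tilde F}\,|\nabla_vG|_+|H|_+\Big).
\end{equation}
\end{prop}
\begin{proof}
Inequality \eqref{q1} follows from \eqref{decomp} and \eqref{u3}. The hypothesis on $\tilde F$ and the Cauchy--Schwarz inequality give $|J^+_{\tilde F}|^2\le A\,J_F^+J_M^+$. Therefore
\[
|\mathcal N_{\tilde F}(G,H)|^2\le A\,\mathcal N_F(H,H)\,\mathcal N_M(G,G).
\]
Now \eqref{q2} follows from \eqref{decomp} and \eqref{u3}--\eqref{u5}.
\end{proof}

\section{Commutator estimates}\label{s5}
Let $F=\bar\mu+G\ge0$, where either $\bar\mu=0$, or $\bar\mu=\mu$ and $\beta\le\beta_+$. Let $0<\tau\le1$. For any function $H$ put $H_\alpha=\tau^{|\alpha_v|}\pa^\alpha H$. Define
\[
\mathcal E_\beta=\sum_{|\alpha|\le N}\|G_\alpha\|_\beta^2,\qquad
\mathcal W_\beta=\sum_{|\alpha|\le N}\|G_\alpha\|_{\beta,+}^2,\qquad
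\Lambda_\beta=\sum_{|\gamma|\le N/2}\sup_x\up{\pa^\gamma G}_\beta .
\]
Since $N\ge23$, \eqref{interp} gives a constant $C_*$ such that
\begin{equation}\label{low}
\Lambda_\beta\le C_*\|G\|_{X_\beta^{N-1}} .
\end{equation}
We assume $\mathcal W_\beta<\infty$ and estimate
\[
\mathcal T_\nn=\sum_{|\alpha|\le N}\big(Q_\nn(F,F)_\alpha,G_\alpha\big)_\beta .
\]
By the Leibniz rule,
\begin{equation}\label{leib}
Q_\nn(F,F)_\alpha=\sum_{\gamma\le\alpha}\binom\alpha\gamma\Big\{Q_\nn(F_\gamma,G_{\alpha-\gamma})+Q_\nn(G_\gamma,\bar\mu_{\alpha-\gamma})\Big\}.
\end{equation}
We shall use the bounds
\begin{equation}\label{scale}
\up{\bar\mu_\gamma}_\beta\lesssim\tau^{|\gamma|},\qquad
\|\nabla_v^jG_{\alpha-\gamma}\|_{\beta,+}\lesssim\tau^{-j}\mathcal W_\beta^{1/2}\quad(j\le|\gamma|).
\end{equation}

\subsection{The quasilinear bound}
\begin{prop}\label{sing}
$\mathcal T_\nn\le C[\nn]_2(1+\tau^{-2}\Lambda_\beta)\mathcal W_\beta$.
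\end{prop}
\begin{proof}
By Lemma \ref{cancel} with $\epsilon=0$, the terms $Q_\nn(G_\gamma,\bar\mu_{\alpha-\gamma})$ contribute $O([\nn]_2\mathcal E_\beta)$. We fix $\alpha$ and consider the terms $(Q_\nn(F_\gamma,G_{\alpha-\gamma}),G_\alpha)_\beta$.

\underline{\it Case 1: $\gamma=0$.} By \eqref{q1}, this term is at most
\[
-\int_{\TT^3}\mathcal N_F(G_\alpha,G_\alpha)\,dx+C[\nn]_2(1+\Lambda_\beta)\mathcal W_\beta .
\]

\underline{\it Case 2: $|\gamma|=1$.} Let $f=w_\beta F\ge0$. In any coordinate direction, Taylor's formula gives $0\le f+y\,\pa f+\frac12y^2\sup|\pa^2f|$ for all $y\in\R$. This yields Glaeser's inequality $|\pa f|^2\le2f\sup|\pa^2f|$.

In an $x$ direction we obtain $|w_\beta\pa_{x_j}F|^2\le2\Lambda_\beta f$. In a $v$ direction we have $w_\beta\pa_{v_j}F=\pa_{v_j}f-2\beta v_jf$. Both $\pa_{v_j}^2f$ and $|v|^2f$ are $O(1+\Lambda_\beta)$, so $|w_\beta\pa_{v_j}F|^2\lesssim(1+\Lambda_\beta)f$. In either case
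\[
|w_\beta F_\gamma|^2\lesssim(\tau^2+\Lambda_\beta)\,w_\beta F,\qquad \up{F_\gamma}_\beta\lesssim\tau+\Lambda_\beta .
\]
By \eqref{q2} with $\delta=1/N$, and by \eqref{scale}, the term is at most
\[
\frac1N\int_{\TT^3}\mathcal N_F(G_\alpha,G_\alpha)\,dx+C[\nn]_2(1+\tau^{-2}\Lambda_\beta)\mathcal W_\beta .
\]
The binomial coefficients of these terms add up to $|\alpha|\le N$. So the integrals are absorbed by Case 1.

\underline{\it Case 3: $|\gamma|\ge2$.} Write $F_\gamma=\bar\mu_\gamma+G_\gamma$. By \eqref{u2} and \eqref{scale}, $\bar\mu_\gamma$ contributes $O([\nn]_2\mathcal W_\beta)$. If $|\gamma|\le N/2$, the same bounds show that $G_\gamma$ contributes $O([\nn]_2\tau^{-2}\Lambda_\beta\mathcal W_\beta)$. If $|\gamma|>N/2$, then $\up{G_{\alpha-\gamma}}_\beta\le\Lambda_\beta$, and Lemma \ref{cancel} gives $O([\nn]_2\Lambda_\beta\mathcal E_\beta)$.
\end{proof}

\subsection{The linear bound}
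\begin{prop}\label{reg}
If $\bar\mu=\mu$, then
\[
\mathcal T_\nn\le-\sum_{|\alpha|\le N}(\mathcal L_\nn G_\alpha,G_\alpha)_\beta+C[\nn]_0(\tau+\Lambda_\beta)\mathcal W_\beta .
\]
\end{prop}
\begin{proof}
Insert $F_\gamma=\mu_\gamma+G_\gamma$ in \eqref{leib}. The two terms in which $\mu$ is not differentiated add up to $-\mathcal L_\nn G_\alpha$. In every other term, one of the two arguments has $\up\cdot_\beta$ norm $\lesssim\tau+\Lambda_\beta$. If it is the first argument we use \eqref{u1}. If it is the second we use Lemma \ref{cancel} and $[\nn]_2\le[\nn]_0$.
\end{proof}

\subsection{The linear-quasilinear estimate}
\begin{thm}\label{lq}
Assume {\bf(A1)}. Let $\nn\le\mm$, $\bar\mu=\mu$, $\frac14\le\beta\le\beta_+$ and $0<\eta\le1$. If $\tau=\eta^2$ and $\Lambda_\beta\le\eta^4$, then
\[
\mathcal T_\nn\le C\eta^{2-2s}\mathcal W_\beta+C\,\mathrm 1_{\beta>1/4}\,\mathcal E_{1/4}.
\]
\end{thm}
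\begin{proof}
Let $\nn_\eta$ and $\nn^\eta$ be the restrictions of $\nn$ to the singular region $\ell<\eta$ and to the regular region $\ell\ge\eta$. Then
\[
[\nn_\eta]_2\le\eta^{2-2s}[\mm]_{2s},\qquad[\nn^\eta]_0\le\eta^{-2s}[\mm]_{2s},\qquad[\nn^\eta]_2\le[\mm]_{2s}.
\]
Apply Proposition \ref{sing} to $\nn_\eta$ and Proposition \ref{reg} to $\nn^\eta$. Both remainders are $O(\eta^{2-2s}\mathcal W_\beta)$. The term containing $\mathcal L_{\nn^\eta}$ is nonpositive for $\beta=1/4$, by \eqref{dirichlet}. For $\beta>1/4$ it is at most $C\mathcal E_{1/4}$, by \eqref{coer1}.
\end{proof}

\section{Energy estimate and decay}\label{s6}
\subsection{The truncated equation}
Let $F_n=\bar\mu+G_n$ solve \eqref{BE} with $Q_{\mm_n}$ in place of $Q$. By \eqref{conj},
\[
|Q_{\mm_n}(G,F)|_\beta\le C_n\min\{|G|_\beta\up F_\beta,\ \up G_\beta|F|_\beta\}.
\]
So $Q_{\mm_n}$ is a bounded bilinear map on $X^N_\beta$. Free transport is a strongly continuous group on this space. Picard iteration therefore gives a unique solution, continuous in $X^N_\beta$, for a time controlled by $n$ and the norm of the datum.

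This solution is nonnegative. Indeed, $f=w_\beta F_n$ is bounded, and $f'_*f'\ge-2\sup|f|\,\sup f_-$. We integrate \eqref{conj} along characteristics, with the loss term as an integrating factor. This gives $\sup f_-(t)\le C\int_0^t\sup f_-$, so $f_-=0$.

Let $\beta(t)$ be smooth and strictly decreasing, with $\beta(0)=\beta_0$ and $\beta_*=\inf\beta>0$. By restarting at any time $t_0$ in the space $X^N_{\beta(t_0)}$, we can continue $F_n$ as long as $\|G_n(t)\|_{X^N_{\beta(t)}}$ stays bounded. Near each $t>0$ the solution is continuous in $X^N_\beta$ for some $\beta>\beta(t)$, which justifies the following computation. Let $\tau(t)$ be smooth and nonincreasing. Commuting $\tau\pa_v$ with the transport term produces $\tau\pa_x$. Hence the functionals of $G_n$ satisfy
\begin{equation}\label{energy}
\frac d{dt}\mathcal E_{\beta(t)}\le2\beta'(t)\big(\mathcal W_{\beta(t)}-\mathcal E_{\beta(t)}\big)+C\tau\mathcal E_{\beta(t)}+2\mathcal T_{\mm_n}.
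\end{equation}
The same inequality holds with a constant $\beta\le\beta_*$ in place of $\beta(t)$.

\begin{lem}\label{limit}
Let $T_n\to T\le\infty$. Suppose that $\|G_n(t)\|_{X^N_{\beta(t)}}\le A(t)$ for $t\le T_n$, where $A$ is continuous. Then a subsequence of $F_n$ converges to a nonnegative classical solution $F=\bar\mu+G$ of \eqref{BE}, defined for finite $t\le T$ and obeying the same bound. Moreover,
\[
\|G_n(t_n)\|_{X^{N-1}_{\beta(t_n)}}\to\|G(t)\|_{X^{N-1}_{\beta(t)}}\qquad\text{if }t_n\le T_n\text{ and }t_n\to t<\infty .
\]
\end{lem}
\begin{proof}
Extend $G_n$ as a constant in time after $T_n$. By Lemma \ref{cancel} and \eqref{hardy}, $\|\pa_tG_n\|_{\beta_*}$ is bounded on bounded time intervals, uniformly in $n$. Lemma \ref{weights} and the Arzel\`a--Ascoli theorem give a subsequence that converges in $X^{N-1}_{\beta_*}$, locally uniformly in time.

Since $\int\ell^2\jp b^{-5}d(\mm-\mm_n)\to0$, Lemma \ref{cancel} shows that $Q_{\mm_n}(F_n,F_n)\to Q(F,F)$. It also shows that $Q(F,F)$ is continuous in time with values in $X^{N-12}_{\beta_*}$. So the limit is a classical solution. By \eqref{hardy}, the region $|v|\ge R$ contributes $O(1/R)$ to the $X^{N-1}_{\beta(t)}$ norms, uniformly in $n$. This gives the last claim.
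\end{proof}

\subsection{Local well-posedness}
\begin{proof}[Proof of Theorem \ref{main}(1)]
Take $\bar\mu=0$, $\tau=1$ and $\beta(t)=\beta_0-Kt$ for $Kt\le\beta_0/2$. By \eqref{energy}, Proposition \ref{sing} and \eqref{low},
\[
\frac d{dt}\mathcal E\le\big(C(1+\mathcal E^{1/2})-2K\big)\mathcal W+(2K+C)\mathcal E .
\]
Let $K$ be a large multiple of $1+\mathcal E(0)^{1/2}$. Then $\mathcal E'\le3K\mathcal E$ as long as $\mathcal E\le4\mathcal E(0)$. So the bound $\mathcal E\le4\mathcal E(0)$ persists up to $T=K^{-1}\min\{\frac13,\frac{\beta_0}2\}$, for every $n$. Lemma \ref{limit} gives the solution.

The difference $H=F-\tilde F$ of two solutions in $L^\infty([0,T];X^N_\beta)$ satisfies
\[
\pa_tH+v\cdot\nabla_xH=Q(F,H)+Q(H,\tilde F).
\]
By \eqref{q1} and Lemma \ref{cancel},
\[
\frac d{dt}\|H\|_{\beta-Kt}^2\le(C-2K)\|H\|_{\beta-Kt,+}^2+2K\|H\|_{\beta-Kt}^2\qquad(Kt\le\beta/2),
\]
where $C$ depends on the two solutions but not on $K$. With $K=C$ we get $H=0$ up to time $\beta/(2K)$. Repeating the argument covers $[0,T]$.
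\end{proof}

\subsection{A priori estimates near Maxwellian}
From now on $\bar\mu=\mu$. Lowering $\beta_0$ if necessary, we assume $\frac14<\beta_0\le\beta_+$. Put $\varsigma=\frac2{2+\kappa}$, $\beta_1=\frac12(\beta_0+\frac14)$, and
\[
\beta(t)=\beta_1+(\beta_0-\beta_1)(1+t)^{-\varsigma/4},\qquad \eta(t)^{2-2s}=\delta_1(1+t)^{-3},\qquad \tau(t)=\eta(t)^2 .
\]
The constant $\delta_1\in(0,1]$ is fixed in the next proof. Constants may now depend on $\beta_0$. We work under the hypothesis
\begin{equation}\label{boot}
C_*\|G(t)\|_{X^{N-1}_{\beta(t)}}\le\eta(t)^4\qquad(0\le t\le T).
\end{equation}
By \eqref{low}, it implies $\Lambda_\beta\le\eta^4\le(1+t)^{-3}$ for all $\beta\le\beta(t)$.

\begin{prop}\label{growth}
If $\delta_1$ is small and $G_n$ satisfies \eqref{boot}, then
\[
\|G_n(t)\|_{X^N_{\beta(t)}}\le C(1+t)^C\|G_0\|_{X^N_{\beta_0}}\qquad(0\le t\le T),
\]
with $C$ independent of $n$ and $T$.
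\end{prop}
\begin{proof}
Insert Theorem \ref{lq} in \eqref{energy}. Since $|\beta'|\gtrsim(1+t)^{-2}$, we can fix $\delta_1$ so that the term $2\beta'\mathcal W_{\beta(t)}$ absorbs $C\eta^{2-2s}\mathcal W_{\beta(t)}$. For the constant weight $\frac14$ we use $\mathcal W_{1/4}\lesssim\mathcal E_{\beta(t)}$ instead. This gives
\[
\frac d{dt}\mathcal E_{\beta(t)}\le C|\beta'|\,\mathcal E_{\beta(t)}+C\mathcal E_{1/4},\qquad
\frac d{dt}\mathcal E_{1/4}\le C(1+t)^{-3}\mathcal E_{\beta(t)} .
\]
So $Y=\mathcal E_{1/4}+(1+t)^{-3/2}\mathcal E_{\beta(t)}$ satisfies $Y'\le C(|\beta'|+(1+t)^{-3/2})Y$, and hence $Y(t)\lesssim Y(0)$. Finally $\|G_n\|_{X^N_{\beta(t)}}^2\le\tau^{-2N}(1+t)^{3/2}Y$.
\end{proof}

\begin{prop}\label{decay}
Let $F=\mu+G$ solve \eqref{BE} on $[0,T]$ and satisfy \eqref{moments} and \eqref{boot}. Then, with constants independent of $T$,
\[
\|G(t)\|_{1/4}\le Ce^{-ct^\varsigma}\|G_0\|_{\beta_0},\qquad
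\|G(t)\|_{\beta(t)}\le Ce^{-ct^{\varsigma/4}}\|G_0\|_{\beta_0}.
\]
\end{prop}
\begin{proof}
The equation reads $\pa_tG+v\cdot\nabla_xG+\mathcal LG=Q(G,G)$, and it preserves \eqref{moments}. Lemma \ref{cancel} gives
\begin{equation}\label{src}
\|Q(G,G)\|_\beta\lesssim(1+t)^{-3}\|G\|_\beta\qquad\big(\tfrac14\le\beta\le\beta(t)\big).
\end{equation}

{\it Step 1: The weight $\frac14$.} Let $\mathcal I$ and $\Pi$ be as in Lemma \ref{macro}. The Cauchy--Schwarz inequality for $\mathcal D$ gives $|\Pi\mathcal LG|_{1/4}^2\lesssim\mathcal D(G)$. Theorem \ref{gap} gives $|\Pi(G-\PP G)|^2_{1/4}\lesssim\mathcal D(G)$. For small $\delta$, the functional $Y=\|G\|_{1/4}^2+\delta\,\mathcal I(G)$ is comparable to $\|G\|^2_{1/4}$. By Lemma \ref{macro}, Theorem \ref{gap} and \eqref{src},
\begin{equation}\label{hypo}
Y'+c\,\|\jp v^{-\kappa/2}G\|_{1/4}^2\le C(1+t)^{-3}Y .
\end{equation}
In particular $\int_0^T\|G\|_{\beta_-}^2dt\lesssim\|G_0\|^2_{1/4}$. By \eqref{coer2} and \eqref{src},
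\[
\frac d{dt}\|G\|_{\beta_1}^2\le C\|G\|_{\beta_-}^2+C(1+t)^{-3}\|G\|_{\beta_1}^2,
\]
so $\|G(t)\|_{\beta_1}\lesssim\|G_0\|_{\beta_0}$.

We now split the velocities as in \cite{Caf,SG}. For any constant $R\ge1$,
\[
Y\lesssim R^\kappa\|\jp v^{-\kappa/2}G\|_{1/4}^2+e^{-cR^2}\|G_0\|^2_{\beta_0}.
\]
With \eqref{hypo} this yields $Y(t)\lesssim(e^{-ctR^{-\kappa}}+e^{-cR^2})\|G_0\|_{\beta_0}^2$. The choice $R=(1+t)^{1/(2+\kappa)}$ proves the first bound.

{\it Step 2: The weight $\beta(t)$.} Let $Z=\|G\|_{\beta(t)}^2$. By \eqref{coer2} and \eqref{src},
\[
Z'+2|\beta'|\,\big\||v|G\big\|_{\beta(t)}^2\le C\|G\|_{1/4}^2+C(1+t)^{-3}Z .
\]
For every $R$ we have $\||v|G\|^2_{\beta(t)}\ge R^2Z-R^2e^{R^2}\|G\|^2_{1/4}$. We take $R^2=(1+t)^{\varsigma/2}$ and use Step 1 to get
\[
Z'+c(1+t)^{\varsigma/4-1}Z\le C(1+t)^{-3}Z+Ce^{-ct^\varsigma}\|G_0\|_{\beta_0}^2 .
\]
Gronwall's inequality gives the second bound.
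\end{proof}

\subsection{Global well-posedness}
\begin{proof}[Proof of Theorem \ref{main}(2)]
For small $\delta_0$, \eqref{boot} is a strict inequality at $t=0$. Let $T_n$ be the supremum of the times up to which $G_n$ exists and satisfies \eqref{boot}. If $T_n<\infty$, Proposition \ref{growth} shows that $F_n$ continues beyond $T_n$. So equality holds in \eqref{boot} at time $T_n$.

Pass to a subsequence with $T_n\to T\in[0,\infty]$. Lemma \ref{limit} gives a nonnegative solution of \eqref{BE} up to time $T$. It satisfies \eqref{boot} and the bound of Proposition \ref{growth}. If $T<\infty$, it satisfies \eqref{boot} with equality at time $T$. On the other hand, Proposition \ref{decay} and \eqref{interp} give
\[
C_*\|G(t)\|_{X^{N-1}_{\beta(t)}}\le C\delta_0(1+t)^Ce^{-ct^{\varsigma/4}},
\]
with constants independent of $T$ and $\delta_0$. The function $\eta$ decays only polynomially. So for small $\delta_0$ the right side is at most $\frac12\eta(t)^4$ for all $t\ge0$. Hence $T=\infty$.

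Estimate \eqref{maingrowth} comes from Proposition \ref{growth}. Interpolating it with the first bound of Proposition \ref{decay} gives \eqref{maindecay}.
\end{proof}

\section{Appendix}
\subsection{The macroscopic estimate}
The following lemma is a form of the estimates of Kawashima \cite{Kaw} and Guo \cite{Guo}. It does not involve the kernel. In this subsection all norms have $\beta=1/4$, and $\Pi$ is the orthogonal projection onto $\mu$ times the polynomials of degree at most $4$.

\begin{lem}\label{macro}
There is a quadratic form $\mathcal I$ with $|\mathcal I(G)|\lesssim\|G\|^2$ and the following property. If $\pa_tG+v\cdot\nabla_xG=U$, $\PP U=0$ and $\int_{\TT^3}\PP G\,dx=0$, then
\[
\frac d{dt}\mathcal I(G)+c\|\PP G\|^2\le C\|\Pi(G-\PP G)\|^2+C\|\Pi U\|^2 .
\]
\end{lem}
\begin{proof}
Fix $k\in\mathbb Z^3\setminus\{0\}$. Let $g=\hat G(k)$, $g_0=\PP g$, $g_1=g-g_0$ and $E=|\Pi g_1|+|\Pi\hat U(k)|$. Let $\mathsf T$ be multiplication by $v\cdot k/|k|$, so that $\pa_tg=-i|k|\mathsf Tg+\hat U$. Put $\mathsf B=(1-\PP)\mathsf T\PP$, $e_0=\mu/|\mu|_{1/4}$ and $e_1=\mathsf Te_0$. The vectors $e_0,e_1$ are orthonormal. On the range of $\PP$, the kernel of $\mathsf B$ is spanned by $e_0$. Thus $g_0=\jp{g,e_0}e_0+O(|\mathsf Bg_0|)$, uniformly in $k$ by rotation invariance.

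Define
\[
I_1=|k|^{-1}\operatorname{Im}\jp{g_1,\mathsf Bg_0},\qquad
I_2=|k|^{-1}\operatorname{Im}\big(\jp{g,e_1}\overline{\jp{g,e_0}}\big).
\]
The equation gives
\begin{align*}
I_1'&=-|\mathsf Bg_0|^2+O(E|g_0|+E^2),\\
I_2'&=-\operatorname{Re}\big(\jp{g,\mathsf Te_1}\overline{\jp{g,e_0}}\big)+|\jp{g,e_1}|^2\le-\tfrac12|g_0|^2+C_1|\mathsf Bg_0|^2+CE^2 .
\end{align*}
Take $\mathcal I=\sum_{k\ne0}(C_1I_1+I_2)$. The mode $k=0$ of $\PP G$ vanishes by assumption.
\end{proof}

\subsection{Proof of Theorem \ref{pot}}
We use Binet's equation for the orbit.

{\it Step 1: Small deviations.} Let $1<u_1\le2$ and $\zeta>u_1\rho_0$. Put $\psi(u)=4r^{-2}\phi(\zeta/u)$, so that
\[
\psi'(u)=-4r^{-2}\zeta u^{-2}\phi'(\zeta/u).
\]
Since $p>1$, $\psi$ is $C^1$ on $[0,u_1]$. Let $\epsilon=\max_{[0,u_1]}|\psi'|$. Regard $u=\zeta/|y|$ as a function of the polar angle $\varphi$, measured from the incoming direction. It solves $u''+u=-\frac12\psi'(u)$ with $u(0)=0$ and $u'(0)=1$. Hence
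\[
u(\varphi)=\sin\varphi-\frac12\int_0^\varphi\sin(\varphi-\varphi')\,\psi'(u(\varphi'))\,d\varphi' .
\]
So $u=\sin\varphi+O(\epsilon)$ in $C^1$, as long as $0\le u\le u_1$ and $\varphi\le2\pi$. If $\epsilon$ is small in terms of $u_1$, then $u$ stays below $u_1$ and returns to $0$ at an angle $\varphi_1=\pi+O(\epsilon)$. The orbit therefore avoids the core and escapes, and
\begin{equation}\label{angle}
\sin\theta=|\sin\varphi_1|=\frac12\Big|\int_0^{\varphi_1}\sin(\varphi_1-\varphi)\,\psi'(u(\varphi))\,d\varphi\Big|\lesssim\epsilon .
\end{equation}
Suppose that $\lambda\to\infty$ and $\lambda\psi'\to\Psi$ uniformly on $[0,u_1]$ along some family of parameters. Then \eqref{angle} gives
\begin{equation}\label{born}
\lambda\sin\theta\to\frac12\Big|\int_0^\pi\Psi(\sin\varphi)\sin\varphi\,d\varphi\Big| .
\end{equation}

{\it Step 2: Proof of {\bf(A1)}.} Take $u_1=2$. There is $\zeta_0\ge1$ such that $\epsilon\lesssim r^{-2}\zeta^{-p}$ for $\zeta\ge\zeta_0$. By \eqref{angle}, and trivially when $\epsilon$ is not small, $\sin\theta\lesssim r^{-2}\zeta^{-p}$ for these $\zeta$. Choose $s\in(1/p,1)$. Then \eqref{kernel} gives
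\[
\omega_s(r)\lesssim r+r\int_0^\infty\min\{1,\jp rr^{-2}\zeta^{-p}\}^{2s}\zeta\,d\zeta\lesssim r+r\big(\jp rr^{-2}\big)^{2/p}.
\]
This is $O(r)$ for $r\ge1$ and $O(r^{1-4/p})$ for $r\le1$. Since $3-4/p>-1$, {\bf(A1)} follows.

{\it Step 3: Proof of {\bf(A2)} with $\kappa=1$.} Fix $\zeta>\rho_0$ and choose $u_1$ accordingly. Apply \eqref{born} with $\lambda=r^2$, and substitute $x=-\zeta\cot\varphi$. As $r\to\infty$,
\[
r^2\sin\theta(\zeta,r)\to2\zeta|I(\zeta)|,\qquad
I(\zeta)=\int_\R\frac{\phi'(\sqrt{\zeta^2+x^2})}{\sqrt{\zeta^2+x^2}}\,dx .
\]
Polar coordinates give $\int_\R I(\sqrt{\zeta^2+y^2})\,dy=-2\pi\phi(\zeta)$. Since $\phi\not\equiv0$, the function $I$ is nonzero on a set of positive measure. By Fatou's lemma,
\[
\liminf_{r\to\infty}r\,\omega_1(r)\ge8\pi\int_{\rho_0}^\infty\zeta^3I(\zeta)^2d\zeta>0 .
\]

{\it Step 4: Potentials singular at the origin.} Suppose that $\rho^{p_0+1}\phi'(\rho)\to c_0\ne0$ as $\rho\to0$. Take $u_1=2$ and $\zeta=r^{-1/p_0}z$ with $1\le z\le2$. With $\rho=\zeta/u$,
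\[
r\psi'(u)=-4z^{-p_0}u^{p_0-1}\rho^{p_0+1}\phi'(\rho)=-4(r\zeta)^{-1}\rho^2\phi'(\rho).
\]
The first expression is $O(u^{p_0-1})$ when $\rho\le1$. The second is $O(r^{-1+1/p_0})$ when $\rho\ge1$. Hence $r\psi'\to-4c_0z^{-p_0}u^{p_0-1}$ uniformly on $[0,2]$ as $r\to\infty$. By \eqref{born}, $r\sin\theta$ has a positive limit for each $z$. Fatou's lemma gives $\omega_1(r)\gtrsim r^{1-2/p_0}$ for large $r$. For $p_0\ge2$ this is {\bf(A2)} with $\kappa=0$. \qed

\end{document}
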